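# Quantum Discrete Logarithms in Generic Groups – The Case of Random Labels

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Shoup's generic group model, the elements of a group of prime order $p$ carry random labels, and an oracle computes the group law on labels. Shor's algorithm finds discrete logarithms with $O(\log p)$ quantum queries to this oracle. Hhan, Yamakawa and Yun proved asymptotically matching lower bounds in a more restrictive model, which hides the labels. They left open the leading constant and the extension to Shoup's model, particularly for hybrid quantum-classical algorithms.

We show that for labels of at least $14\log_2 p$ bits, the quantum query complexity in Shoup's model is $(1+o(1))\log_2 p$. For the same labels, a hybrid algorithm with $Q$ queries in total needs $\Omega(\log p/\log Q)$ quantum queries between some two consecutive measurements.

We also prove an $\Omega(\log p)$ query bound for labels of every length. The corresponding depth bound does not extend. When an inverse-polylogarithmic fraction of all strings are labels, $O(\log\log p)$ rounds of polylogarithmically many queries suffice, while long labels require $(\frac12+o(1))\log_2 p$ rounds.

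## 1 Introduction

The discrete logarithm problem is to recover $x$ from $g$ and $g^x$ in a group of prime order $p$. A *generic* algorithm uses the group only through its operation. In Maurer's formalization [Mau05], the elements sit in registers that the algorithm cannot inspect. In Shoup's [Sho97], the algorithm sees a random label for each element and may process labels however it likes.

Classically, the two models are equivalent for this problem [Zha22]. The proof samples labels lazily, so it does not apply to superposition queries. A quantum algorithm can measure a label in any basis, or query a superposition of all strings. The quantum version of Shoup's model appears in [Zha21], but the known lower bounds are for Maurer's model. They concern three resources.

**Number of queries.** Shor's algorithm [Sho94] uses $O(\log p)$ group operations. The variants of Ekerå and Håstad [EH17, Eke21] shorten each run by making more runs. Hhan, Yamakawa and Yun [HYY24] prove a lower bound of about $\frac14\log_2 p$ and ask for the right constant. Hhan [Hha24] obtains $\frac12\log_2 p$ when the operand registers are chosen classically. The authors of [HYY24] expect their bound to extend to Shoup's model when the label space is much larger than the group.

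**Hybrid algorithms.** Classical precomputation reduces the number of operations that must be performed coherently. Suppose an algorithm makes $Q$ operations in total and periodically measures all its qubits. By [HYY24], some interval between measurements must contain $\Omega(\log p/\log Q)$ operations, and some interval must have depth $\Omega(\log\log p-\log\log Q)$. The authors state that they do not know how to extend these bounds to Shoup's model.

**Parallel queries.** Shor's algorithm parallelizes well once the repeated squares of the inputs are known [CW00]. Counting that precomputation, every algorithm in Maurer's model needs depth $\Omega(\log p)$, whatever its width [HYY24].

### 1.1 Our Results

All our results are in Shoup's model, and logarithms are base 2. Let $N$ be the number of strings of the label length. We call labels *long* if $N\ge p^{14}$.

- For long labels, the query complexity is $(1+o(1))\log p$. A $q$-query algorithm succeeds with probability $O(q^7 2^q/p)$, and $(1+o(1))\log p$ queries suffice (Theorem 4.1).
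- For long labels, both hybrid bounds above hold, with no limit on classical memory (Theorem 5.1).
- For every $N\ge p$, a $q$-query algorithm succeeds with probability at most $(3\cdot16^q+1)/p$. A similar bound holds for decisional Diffie–Hellman (Theorem 5.3).
- With polylogarithmically many queries, the optimal number of rounds is $(\frac12+o(1))\log p$ if $N/p$ grows faster than every power of $\log p$. It is $O(\log\log p)$ if $N/p$ is polylogarithmic (Theorem 5.5). So the quantum versions of the two models are *not* equivalent with respect to depth.

We count only queries, and do not claim that our classical post-processing is efficient. As [HYY24] note, leading constants depend on how the operation is supplied. Ours are for the standard oracle, which XORs its answer into a register, and not for their in-place gate. We do not treat their memory-bounded model. The exact query constant and the hybrid bounds remain open for short labels.

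### 1.2 Our Techniques

With $q$ operations one can reach $\alpha+\beta x$ for coefficients up to $2^q$. There are about $4^q$ such expressions, so counting them gives only $q\ge\frac12\log p$. The missing factor of two is the cost of erasing intermediate values.

To charge for erasure, we decompose the algorithm's state by its Fourier support as a function of the labeling, as in Zhandry's compressed oracles [Zha19]. Up to a small error, the support evolves by the rules of a reversible pebble game [Ben89]. We compare the real execution with one in the group $\mathbb Z_p^2$, where $x$ is a formal variable. The two differ only when distinct formal points or supports merge in the real group. This leads to a counting problem, much as Zhandry's analysis of oracle classification [Zha15] leads to counting characters that agree on a subgroup. We solve it by an area estimate in the plane.

For hybrid algorithms, the difficulty is that classical memory may hold arbitrary functions of labels. We show that each quantum stage can be simulated from a short list of labels that it queries with noticeable weight. The argument is related to presampling [Unr07] and to learning heavy queries [BM09].

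For short labels, we show that any $2q$ oracle entries have exactly the same joint distribution for almost all $x$. This avoids lazy sampling altogether.

Our algorithms combine known ingredients: short exponents with several runs [EH17, Eke21], fast evaluation of powers [Yao76, BGMW92], and the multidimensional sampling of Regev [Reg25] and Ekerå–Gärtner [EG24].

## 2 Preliminaries

Throughout, $n=\lceil\log p\rceil$. For real $\theta$, $\|\theta\|$ is the distance to the nearest integer.

**Quantum query model.** A query to a function $O$ is the unitary $|i,y\rangle\mapsto|i,y\oplus O(i)\rangle$, which we also write as $O$. An algorithm alternates queries with arbitrary unitaries, which may depend on its classical input, and ends with a projective measurement. A *round* is a batch of queries on disjoint registers. We use two standard facts.

- *Polynomial method* [BBC+01, Zha12]. Fix the input. Each output probability of a $q$-query algorithm is a linear combination, with coefficients independent of $O$, of indicators that $O$ agrees with a table of at most $2q$ entries.
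- *Phase estimation* [CEMM98]. Apply the inverse Fourier transform to $W^{-1/2}\sum_{z=0}^{W-1}e^{2\pi i\theta z}|z\rangle$, measure, and divide by $W$. The result $\alpha$ satisfies $\|\alpha-\theta\|\le\delta$ except with probability $O(1/(\delta W))$.

## 3 Discrete Logarithms With Random Labels

Let $N=2^m\ge p$, and let $\sigma:\mathbb Z_p\to\{0,1\}^m$ be a uniformly random injection. Strings in its image are *valid*. For $s=\pm1$, the group oracle is
$$O(u,v,s)=\begin{cases}(1,\sigma(a+sb))&\text{if }u=\sigma(a)\text{ and }v=\sigma(b),\\ 0^{m+1}&\text{if }u\text{ or }v\text{ is invalid.}\end{cases}$$
We call $u$ and $v$ the *operands*.

**The Discrete Logarithm Problem.** Given $\sigma(1)$ and $\sigma(x)$ for a uniform $x\in\mathbb Z_p$, output $x$. Shoup [Sho97] proved that a classical algorithm making $T\ge1$ queries, all on labels it has already received, succeeds with probability $O(T^2/p)$.

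**Sampling.** All our algorithms use the following procedure. Given the labels of the coordinates of $\mathbf u\in\mathbb Z_p^t$, prepare
$$W^{-t/2}\sum_{\mathbf z\in\{0,\dots,W-1\}^t}|\mathbf z\rangle|\sigma(\mathbf z\cdot\mathbf u)\rangle,\qquad W=2^w.$$
Phase estimation on each $z_i$ gives a *sample* $(\alpha_1,\dots,\alpha_t)$.

Fix $\delta>0$. A vector $\mathbf v\in\mathbb Z_p^t$ is *consistent* with the sample if some $\kappa\in\mathbb Z_p$ has $\|\alpha_i-\kappa v_i/p\|\le\delta$ for all $i$. Define
$$B_j=\{\mathbf b\in\mathbb Z_p^t:\|b_i/p\|\le2j\delta\text{ for all }i\},\qquad \pi(\mathbf v)=\Pr_{\kappa\in\mathbb Z_p}[\kappa\mathbf u\in\mathbb Z_p\mathbf v+B_1].$$

**Lemma 3.1.** *Let $\mathcal V\subseteq\mathbb Z_p^t$ contain $\mathbf u$, and suppose $\pi(\mathbf v)\le\pi_0$ for every other $\mathbf v\in\mathcal V$. Take $r$ samples. Except with probability $O(rt/(\delta W))+|\mathcal V|\pi_0^r$, the only vector of $\mathcal V$ consistent with all of them is $\mathbf u$.*

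*Proof.* Expand the label register in the orthonormal vectors $p^{-1/2}\sum_y e^{-2\pi i\kappa y/p}|\sigma(y)\rangle$. This shows that the other registers are a uniform mixture, over $\kappa$, of products of phase states with phases $\kappa u_i/p$. Except with probability $O(rt/(\delta W))$, all $rt$ estimates are within $\delta$ of their phases.

In that case $\mathbf u$ is consistent with every sample. If $\mathbf v$ is also consistent, then $\kappa\mathbf u\in\mathbb Z_p\mathbf v+B_1$ for each of the $r$ independent values of $\kappa$. A union bound over $\mathbf v$ finishes the proof. ∎

## 4 Our Main Theorem

**Theorem 4.1.**

1. *For every $N\ge p$, the discrete logarithm problem can be solved with probability $1-o(1)$ using $n+O(n/\sqrt{\log n})$ queries.*
2. *If labels are long, every algorithm making $q\ge1$ queries succeeds with probability $O(q^72^q/p)$. In particular, constant success probability requires $n-O(\log n)$ queries.*

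### 4.1 The Algorithm

Take $\mathbf u=(1,x)$ and $\mathcal V=\{(1,x'):x'\in\mathbb Z_p\}$. For an integer $\ell$ with $5\le\ell\le\frac12\log p$, set
$$\delta=2^{-\ell}p^{-1/2},\qquad w=\lceil n/2\rceil+\ell+\lceil2\log n\rceil,\qquad r=\lceil2n/\ell\rceil.$$

Let $x'\ne x$. If $\kappa(1,x)=\kappa'(1,x')+\mathbf b$, then $\kappa(x-x')=b_2-b_1x'$, so $\mathbf b$ determines $\kappa$. Hence
$$\pi((1,x'))\le\frac{|B_1|}{p}\le\frac{(4\delta p+1)^2}{p}\le25\cdot4^{-\ell}\le2^{-\ell}.$$
Since $\delta W\ge n^2$, Lemma 3.1 shows that $r$ samples determine $x$ except with probability $O(1/n)$.

It remains to count queries. First compute the labels of $0$, and of $2^i$ and $2^ix$ for $i<w$. This takes fewer than $2w$ classical queries and is done only once.

For each sample, write $z_1$ and $z_2$ in base $2^c$, where $c=\lfloor\frac12\log n\rfloor$. Then $z_1+z_2x=\sum_{i=1}^k d_iG_i$, where $k=2\lceil w/c\rceil$, the $d_i$ are digits, and the $G_i$ are precomputed. Following [Yao76, BGMW92], we use
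$$\sum_i d_iG_i=\sum_{j=1}^{2^c-1}\ \sum_{i:\,d_i\ge j}G_i.$$
Letting $j$ decrease and maintaining both sums takes at most $k+2^c$ additions. We pad with additions of $0$, so that this number does not depend on $\mathbf z$. Selecting the operands as a function of $\mathbf z$ costs no queries.

Computing into fresh registers, copying the result and uncomputing takes $2(k+2^c)=O(n/\log n)$ queries per sample. With $\ell=\lceil n/\sqrt{\log n}\rceil$, the total is
$$2w+r\cdot O(n/\log n)=n+O(n/\sqrt{\log n}).$$

### 4.2 The Lower Bound

We may assume $2^{q+1}<p$, since the bound is otherwise trivial. The case $x=1$ contributes at most $1/p$. For $x\ne1$, the two input labels form a uniform pair of distinct strings, independent of $x$. Fix them to be $\gamma_1,\gamma_2$.

**Two executions.** We run the algorithm over two groups $\Gamma$, each with two *base points*:

- the *real* group $\mathbb Z_p$, with base points $1$ and $x$;
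- the *formal* group $\mathbb Z_p^2$, with base points $e_1$ and $e_2$.

In both cases, let $\sigma:\Gamma\to\{0,1\}^m$ be a uniformly random *function* sending the base points to $\gamma_1,\gamma_2$. The oracle answers $0^{m+1}$ unless each operand has exactly one preimage. In the real group, $\sigma$ is injective with probability at least $1/2$, and conditioning on this event gives the true experiment. So this change costs at most a factor of two.

View the algorithm's state as a vector-valued function of $\sigma$, with norm $\|f\|^2=\mathbb E_\sigma\|f(\sigma)\|^2$. The oracle acts pointwise and is unitary. Let $\psi_t$ and $\Phi_t$ be the real and formal states after $t$ queries and the unitary that follows. Note that $\Phi_t$ does not depend on $x$.

For a non-base point $c$, let $E_c$ be the projector that averages over $\sigma(c)$, and let $\bar E_c=I-E_c$. A *configuration* is a set $D$ of non-base points, and $D^+$ denotes $D$ together with the base points. Let $\mathcal K_D$ be the range of
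$$\prod_{c\in D}\bar E_c\prod_{c\notin D^+}E_c.$$
These subspaces form an orthogonal decomposition, and the algorithm's own unitaries preserve each of them. A function in $\mathcal K_D$ depends only on the labels of $D$.

**The pebble game.** A *move* changes $D$ to $D'$ by adding or removing a single point $a\pm b$, where $a,b\in(D\cap D')^+$. Let $\mathcal D_t$ be the set of formal configurations reachable from $\emptyset$ in at most $t$ moves.

**Lemma 4.2.** *In either group there is an operator $\tilde O$ with $\|O-\tilde O\|\le\eta:=12/p$ that maps each $\mathcal K_D$ into the sum of $\mathcal K_D$ and the spaces $\mathcal K_{D'}$ with $D'$ one move from $D$.*

*Proof.* The oracle is block diagonal in $(u,v,s)$, so fix these values. Let $X_c$ XOR $(1,\sigma(c))$ into the answer register. For $a,b,c\in\Gamma$, let $Y^{ab}_c$ be multiplication by the indicator of the event
$$(\sigma(c)=u\iff c=a)\quad\text{and}\quad(\sigma(c)=v\iff c=b).$$
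With $Y^{ab}=\prod_cY_c^{ab}$, we have
$$O=I+\sum_{a,b}Y^{ab}(X_{a+sb}-I)Y^{ab}.$$
Define
$$\tilde Y_c^{ab}=\begin{cases}Y_c^{ab}&\text{if }c\text{ is a base point},\\ \bar E_cY_c^{ab}\bar E_c&\text{if }c\in\{a,b\}\text{ is not a base point},\\ E_c+\bar E_cY_c^{ab}\bar E_c&\text{otherwise.}\end{cases}$$
In the second case, $\|Y_c^{ab}E_c\|\le N^{-1/2}$. In the third, $\|(I-Y_c^{ab})E_c\|\le(2/N)^{1/2}$. Thus each $\tilde Y_c^{ab}$ is a contraction within $3N^{-1/2}$ of $Y_c^{ab}$. Put $\tilde Y^{ab}=\prod_c\tilde Y_c^{ab}$ and
$$\tilde O=I+\sum_{a,b}\tilde Y^{ab}(X_{a+sb}-I)\tilde Y^{ab}.\tag{4.1}$$
Each of the $|\Gamma|^2$ terms has changed by at most $12|\Gamma|N^{-1/2}$. Since $|\Gamma|\le p^2$ and $N\ge p^{14}$, the total change is at most $12/p$.

The operator $\tilde Y^{ab}$ preserves every $\mathcal K_D$, and annihilates it unless $a,b\in D^+$. The operator $X_c$ commutes with $E_{c'}$ for $c'\ne c$, so it can change only whether $c\in D$. The claim follows. ∎

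By induction, the component of $\Phi_t$ outside $\bigoplus_{D\in\mathcal D_t}\mathcal K_D$ has norm at most $t\eta$.

**The counting problem.** The next lemma is the source of the leading constant.

**Lemma 4.3.** *For every $F\in\mathcal D_q$ there is a set $S(F)\subseteq\mathbb Z_p^2$ of size at most $9(q+2)^22^q$ with the following property. Every $F'\in\mathcal D_q$ that is not contained in $F$ contains a point of $S(F)\setminus F$.*

*Proof.* Take a sequence of at most $q$ moves reaching $F'$. List the distinct points it adds as $c_1,c_2,\dots$, in order of first addition. Each is a sum or difference of two earlier points or base points. The same formulas over $\mathbb Z^2$ give coordinates of absolute value at most $2^q<p/2$. So we may identify all reachable points with their centered integer representatives.

Let $c_j$ be the first point of the list in $F'\setminus F$. Let $h$ be the number of $i<j$ with $c_i\notin F$. These $h$ points are not in $F'$, so each was also removed. Therefore
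$$j+h\le q.$$

Adding a sum or difference of two points at most doubles the largest absolute determinant of a pair. Hence every pair among $e_1,e_2,c_1,\dots,c_j$ has absolute determinant at most $2^j$.

Let $A=F^+\cap\{e_1,e_2,c_1,\dots,c_{j-1}\}$. Choose $a,b\in A$ maximizing $\Delta=|\det(a,b)|$, so that $1\le\Delta\le2^q$. Consider the maximum norm in the basis $a,b$:
$$\|y\|_{a,b}=\frac{\max(|\det(y,b)|,\ |\det(a,y)|)}{\Delta}.$$
We bound $\|c_j\|_{a,b}$ in two ways.

- The determinant bound gives $\|c_j\|_{a,b}\le2^j/\Delta$.
- Every point of $A$ has norm at most 1. Each of the other $h+1$ points among $c_1,\dots,c_j$ at most doubles the largest norm seen so far. So $\|c_j\|_{a,b}\le2^{h+1}$.

Multiplying the two bounds gives $\|c_j\|_{a,b}\le R:=\sqrt{2^{q+1}/\Delta}$.

The lattice $\mathbb Za+\mathbb Zb$ has $\Delta$ cosets in $\mathbb Z^2$, and $R\ge1$. So at most $\Delta(2R+1)^2\le18\cdot2^q$ integer points have norm at most $R$. Let $S(F)$ be the union of these sets, reduced modulo $p$, over all pairs in $F^+$ with $1\le\Delta\le2^q$. There are at most $(q+2)^2/2$ pairs. ∎

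Let $\mathrm{ev}_x(\alpha,\beta)=\alpha+\beta x$. Call $D\in\mathcal D_q$ *faithful* if $\mathrm{ev}_x$ is injective on $D^+$. Call it *isolated* if it is faithful and no other faithful member of $\mathcal D_q$ has the same image. Finally, call $D\in\mathcal D_{q-1}$ *safe* if:

1. $\mathrm{ev}_x$ is injective on $D^+\cup(D^++D^+)\cup(D^+-D^+)$;
2. $D$ and all configurations one move from $D$ are isolated.

**Corollary 4.4.** *Each $D\in\mathcal D_{q-1}$ is unsafe for at most $K=O(q^52^q)$ values of $x$.*

*Proof.* Two distinct points have the same image for at most one $x$. So condition 1 fails for $O(q^4)$ values. When it holds, each of the $O(q^2)$ configurations $F$ in condition 2 is faithful.

Suppose such an $F$ is not isolated. Then another $F'\in\mathcal D_q$ of the same size has the same image. By Lemma 4.3, some point of $S(F)\setminus F$ has the same image as a point of $F$. This happens for at most $q|S(F)|$ values of $x$. ∎

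**Comparing the executions.** For faithful $D$, the map $f\mapsto(\sigma\mapsto f(\sigma\circ\mathrm{ev}_x))$ is an isometry from the formal space $\mathcal K_D$ onto the real space $\mathcal K_{\mathrm{ev}_x(D)}$. Let $J$ act in this way on isolated configurations, and as zero on all others.

Distinct isolated configurations have distinct images, so $\|J\|\le1$. Also, $J$ commutes with the algorithm's unitaries and measurement. Since $\emptyset$ is isolated, $\psi_0=J\Phi_0$.

We claim that $\tilde OJf=J\tilde Of$ whenever $f\in\mathcal K_D$ and $D$ is safe. In (4.1), only terms with $a,b\in D^+$ act on $f$, and only their images under $\mathrm{ev}_x$ act on $Jf$. The term for $(a,b)$ involves only the points of $Z=D^+\cup\{a+sb\}$, because for $c\notin Z$ the factor $\tilde Y^{ab}_c$ fixes functions that do not depend on $\sigma(c)$.

By condition 1, $\mathrm{ev}_x$ is injective on $Z$. It also preserves base points and sums. It therefore carries this formal term to the corresponding real term. By condition 2, $J$ performs exactly this relabeling on every resulting configuration. This proves the claim.

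It follows that $OJ-JO$ has norm at most $2\eta$ on the sum of the safe spaces. It has norm at most 2 everywhere. Let $\beta_t(x)$ be the norm of the component of $\Phi_t$ on unsafe configurations in $\mathcal D_t$, and let $\epsilon_t(x)=\|\psi_t-J\Phi_t\|$. For $t<q$,
$$\epsilon_{t+1}(x)\le\epsilon_t(x)+\|(OJ-JO)\Phi_t\|\le\epsilon_t(x)+2\eta+2\big(t\eta+\beta_t(x)\big).$$
Summing and applying Cauchy–Schwarz,
$$\epsilon_q(x)^2\le8q^4\eta^2+8q\sum_{t<q}\beta_t(x)^2.$$
Because $\Phi_t$ is a unit vector independent of $x$, Corollary 4.4 gives $\sum_{x\ne1}\beta_t(x)^2\le K$.

Let $\Pi_x$ project onto the output $x$. Then $\|\Pi_x\psi_q\|\le\|\Pi_x\Phi_q\|+\epsilon_q(x)$ and $\sum_x\|\Pi_x\Phi_q\|^2\le1$. Therefore
$$\frac1p\sum_{x\ne1}\|\Pi_x\psi_q\|^2\le\frac{2+16pq^4\eta^2+16q^2K}{p}=O\!\left(\frac{q^72^q}{p}\right).$$
This proves Theorem 4.1. ∎

## 5 Extensions

### 5.1 Hybrid Algorithms

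A *hybrid* algorithm has an unbounded classical memory, initially holding its input, and runs in stages. Each stage chooses a query circuit as a function of the memory, runs it on fresh qubits, and appends the result of measuring all of them. A classical query is a stage with one query.

We allow $Q$ stages with at most $Q$ queries each. This includes every hybrid algorithm making $Q$ queries in total.

**Theorem 5.1.** *Let labels be long, $Q\ge2$, and $1\le q,d\le Q$.*

1. *If every stage makes at most $q$ queries, the success probability is at most $Q^{O(q)}/p$.*
2. *If every stage has at most $d$ rounds, the success probability is at most $Q^{O(2^d)}/p$.*

Constant success probability therefore requires $q=\Omega(\log p/\log Q)$ and $d\ge\log\log p-\log\log Q-O(1)$. These bounds apply to a single stage, however the work is divided among the stages.

We prove the theorem by classical simulation. For now, the simulator may also make *tests*, which ask whether a string is valid.

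**Lemma 5.2.** *In the two cases of Theorem 5.1, there is a number $M=Q^{O(q)}$, respectively $M=Q^{O(2^d)}$, such that the following holds when $QM\le\sqrt p$ and $p\ge16$. For every fixed stage circuit, a deterministic classical procedure with at most $M$ queries and $2QMp^5$ tests either fails or outputs a vector within $2Mp^{-2}$ of the circuit's final state. Its operands are always earlier answers or strings that passed a test. It fails with probability at most $2QN^{-10Q^2}$ over $\sigma$.*

*Proof.* Consider a vector $\varphi$ of norm at most 1, just before a round. The *weight* of a string is the squared norm of the part of $\varphi$ in which that string is an operand. Call the string *heavy* if its weight is at least $p^{-5}$. At most $2Qp^5$ strings are heavy.

For a list $\Lambda$ of valid labels, let $O_\Lambda$ answer like $O$ when both operands are in $\Lambda$, and answer $0^{m+1}$ otherwise. If no valid label outside $\Lambda$ is heavy, then
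$$\text{using }O_\Lambda\text{ in place of }O\text{ in this round changes the result by at most }2\sqrt{p\cdot p^{-5}}=2p^{-2}.\tag{5.1}$$

Suppose $\varphi$ is determined by the labels of a fixed set of group elements. Conditioned on those labels and on any further ones, the label of a new element is heavy with probability at most $\rho=2Qp^5/(N-p)$. Put $k=20Q^2$ and $\theta=Mp\rho$. Our assumptions give $\theta\le4p^{6.5}/N\le N^{-1/2}$.

*Case 1.* Pad the circuit to exactly $q$ queries. Maintain an ordered list $\Lambda_0$ of valid labels, initially empty, and build a tree of depth $q$. Each node $\nu$ has a list $\Lambda_\nu$ and a vector $\varphi_\nu$. The root has the list $\Lambda_0$ and the state before the first query. A node at depth less than $q$ has the following children.

- For each $u,v\in\Lambda_\nu$ and $s=\pm1$, there is one child. Project $\varphi_\nu$ onto the query $(u,v,s)$, obtain the answer by a classical query, XOR it in, and apply the circuit's next unitary. Append the answer's label to the list if it is new.
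- There is one further child, with the same list. Project $\varphi_\nu$ onto all remaining queries and apply the next unitary.

The children's vectors sum to the next unitary applied to $O_{\Lambda_\nu}\varphi_\nu$.

Test the heavy strings at every internal node. If some node $\nu$ has a valid heavy string $y\notin\Lambda_\nu$, restart with $\Lambda_0$ equal to $\Lambda_\nu$ followed by $y$. Fail at the $k$-th restart. If a tree is completed without a restart, output the sum of its leaf vectors.

Lists have length at most $L=k(q+1)+q$. A node is addressed by list positions and signs, so there are at most $P=(q+1)(2L^2+1)^q$ addresses. Take $M=kP=Q^{O(q)}$. The query and test bounds follow. Summing (5.1) over the nodes bounds the output error.

A failure is described by $k$ node addresses together with the $k$ group elements whose labels caused the restarts. There are at most $(Pp)^k$ descriptions. Fix one. It determines the group elements underlying all the lists involved.

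At each restart, $\varphi_\nu$ is a function of the labels in $\Lambda_\nu$. This list contains the lists from all earlier restarts, and it does not contain $y$. Exposing labels in order, we see that the description applies with probability at most $\rho^k$. So the failure probability is at most $\theta^k\le N^{-10Q^2}$.

*Case 2.* Maintain one simulated state and one list $\Lambda$, initially empty. Before round $t$, use tests to find the set $H_t$ of valid heavy strings outside $\Lambda$. Fail if $|H_t|\ge k$. Otherwise, add $H_t$ to $\Lambda$ and query all sums and differences of pairs in $\Lambda$. Simulate the round with $O_\Lambda$, and then add the answers to $\Lambda$.

In each round, $|\Lambda|+k$ is replaced by at most $4(|\Lambda|+k)^2$. So $M=d(4k)^{2^d}$ bounds the number of queries, and (5.1) bounds the error.

A failure in round $t$ is described by the group elements underlying $H_1,\dots,H_{t-1}$, together with those underlying $k$ members of $H_t$. There are at most $p^j$ ways to name a set of $j$ elements. Exposing labels in order, each named element is heavy with conditional probability at most $\rho$. So the failure probability is at most
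$$\sum_{t=1}^d\Big(\sum_{j\ge0}\theta^j\Big)^{t-1}\theta^k\le2Q\theta^k\le2QN^{-10Q^2}.\qquad∎$$

Now we prove Theorem 5.1. We may assume the conditions of Lemma 5.2, since the bounds are otherwise trivial. The lemma concerns a fixed circuit, whereas the algorithm chooses its circuits using information about $\sigma$. We first bound that information.

A query acts on $3m+2$ qubits. It is therefore a combination of $4^{3m+2}\le N^7$ Pauli operators, with coefficients whose squared magnitudes sum to 1. Expand every query of a stage in this way. By Cauchy–Schwarz, each outcome has probability at most $N^{7Q}$ times its probability when the queries are replaced by uniformly random Pauli operators. The latter probability does not depend on $\sigma$.

The two input labels cost another factor of $N^2$. So the memory $\tau$ before any given stage satisfies
$$\Pr[\tau\mid\sigma,x]\le N^{9Q^2}\mu(\tau)$$
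for a distribution $\mu$ independent of $\sigma$ and $x$. Hence the procedure of Lemma 5.2 fails on the circuit actually chosen with probability at most $2QN^{-Q^2}$.

Replace every stage by that procedure, and sample its outcome from the normalized output vector. Coupling the two executions stage by stage changes the success probability by $O(Q^2N^{-Q^2}+QMp^{-2})=O(1/p)$. The resulting classical algorithm makes at most $QM$ queries and $2p^6$ tests.

Finally, answer each test by declaring a string valid exactly when it has already appeared as an input or an answer. The modified algorithm queries only labels it has received. Given its view, any other string is valid with probability at most $p/N$. So some test is answered wrongly with probability at most $2p^7/N=O(1/p)$. Shoup's theorem now bounds the success probability by $O((QM)^2/p)$. ∎

### 5.2 Short Labels

When $N$ is close to $p$, an algorithm can guess valid labels, and the preceding arguments do not apply. A logarithmic lower bound still holds.

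**Theorem 5.3.** *For every $N\ge p$, a $q$-query algorithm solves the discrete logarithm problem with probability at most $(3\cdot16^q+1)/p$. Its advantage in distinguishing the labels of $(1,x,y,xy)$ from those of $(1,x,y,z)$, for independent uniform $x,y,z$, is $O(256^q/p)$.*

Call $\mathbf a\in\mathbb Z_p^k$ *generic* if $\mathbf c\cdot\mathbf a\ne0$ for every integer vector $\mathbf c\not\equiv0\pmod p$ with entries of absolute value at most $4^q$. In particular, the coordinates of a generic vector are distinct.

**Lemma 5.4.** *The output distribution of a $q$-query algorithm on input $\sigma(a_1),\dots,\sigma(a_k)$ is the same for all generic $\mathbf a$.*

*Proof.* Fix distinct strings $\gamma_1,\dots,\gamma_k$ and a table of at most $2q$ oracle entries. By the polynomial method, it suffices to show that
$$\Pr_\sigma[\sigma(a_i)=\gamma_i\text{ for all }i,\text{ and }O\text{ agrees with the table}]$$
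is the same for all generic $\mathbf a$.

Split this event according to the set $V$ of valid strings among the $\gamma_i$ and the strings in the table. Only sets $V$ that contain every $\gamma_i$ and agree with the table about validity contribute. For such a $V$, all injections $y:V\to\mathbb Z_p$ are equally likely to be the restriction of $\sigma^{-1}$. We must therefore count the injections that satisfy $y(\gamma_i)=a_i$ and at most $2q$ equations $y(u)+y(v)-y(w)=0$.

By inclusion–exclusion, this count is a fixed integer combination of the numbers of *all* solutions to systems obtained by identifying some variables. A system that identifies two of the $\gamma_i$ has no solutions. Any other system has the form $A\mathbf y+C\mathbf a=0$, where each row of $(A\mid C)$ is of the form $e_u+e_v-e_w$.

Every minor of $(A\mid C)$ has absolute value at most $2^{2q}$. This is a case of Schinzel's inequality [Sch78]. To see it, split each row as $(e_u-e_w)+e_v$ and expand by multilinearity. Each resulting matrix has at most one $+1$ and one $-1$ per row, and so has determinant $0$ or $\pm1$.

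Now work modulo $p$. If every column of $C$ lies in the column space of $A$, the number of solutions is $|\ker A|$ for every $\mathbf a$.

Otherwise, take a maximal nonsingular square submatrix of $A$. It can be bordered by one more row and some column of $C$ to give a nonzero determinant. Keep that row fixed, and let $c_i$ be the determinant obtained with column $i$ of $C$. Then $\mathbf c\not\equiv0$ and $|c_i|\le4^q$. A solution would force $\mathbf c\cdot\mathbf a=0$, so there are none for generic $\mathbf a$. ∎

Now we prove Theorem 5.3. The pair $(1,x)$ is non-generic for at most $4^q(2\cdot4^q+1)\le3\cdot16^q$ values of $x$. By Lemma 5.4, the success probabilities for all other $x$ sum to at most 1.

For Diffie–Hellman, each of the $O(256^q)$ vectors $\mathbf c$ gives a nonzero polynomial of degree at most 2 in either experiment. Each such polynomial vanishes with probability at most $2/p$. So in both experiments the input is generic except with probability $O(256^q/p)$. ∎

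### 5.3 Parallel Queries

Here the length of the labels changes the answer.

**Theorem 5.5.**

1. *An algorithm with $Q$ queries in $d$ rounds succeeds with probability $O(4^d/p+dQp/N)$.*
2. *For every $N\ge p$, success probability $1-o(1)$ is achievable with $O(n^2)$ queries in $n/2+O(\log n)$ rounds.*
3. *It is also achievable with $O(n^3\log n+nN/p)$ queries in $O(\log n)$ rounds.*

Parts 1 and 2 determine the number of rounds up to $O(\log n)$ when $Q=n^{O(1)}$ and $N/p=n^{\omega(1)}$. Part 3 shows that the depth bound of [HYY24] fails in Shoup's model when $N/p=n^{O(1)}$.

Now we prove the three parts.

**Part 1.** Assume $2^{d+1}<p$, since the bound is otherwise trivial. Let $S_t=\{\alpha+\beta x:|\alpha|+|\beta|\le2^t\}$. Consider a restricted execution whose oracle in round $t$ answers only when both operands lie in $\sigma(S_{t-1})$.

The restricted state before round $t$ depends only on the labels of $S_{t-1}$. Given those labels, any other string is valid with probability at most $p/N$. If round $t$ has $Q_t$ queries, using the true oracle in that round changes the state by expected squared norm at most $8Q_tp/N$. Telescoping as in [BBBV97], the true and restricted final states have expected squared distance at most $8dQp/N$.

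For all but $O(4^d)$ values of $x$, the expressions defining $S_d$ take distinct values. For all such $x$, the restricted execution has the same output distribution. The bound follows.

**Part 2.** Use the parameters of Section 4.1 with $\ell=5$. The two doubling chains take $w=n/2+O(\log n)$ rounds. Then take all $r=O(n)$ samples in parallel. Each is a sum of $2w$ precomputed elements or zeros, which we compute and uncompute along a binary tree.

**Part 3.** In one round, query $(u,u,+1)$ for $\lceil4nN/p\rceil$ independent uniform strings $u$. With probability $1-o(1)$, at least $n$ of them are valid. The first $n$ valid strings label independent uniform elements $u_3,\dots,u_{n+2}$. Set $\mathbf u=(1,x,u_3,\dots,u_{n+2})$ and $\delta=1/100$.

Let $\mathcal V$ consist of the vectors $\mathbf v$ with $v_1=1$ such that $\kappa\mathbf v\notin B_6$ for all $\kappa\ne0$. For $p\ge100$, a uniform element $y$ has $\|y/p\|\le12\delta$ with probability at most $1/4$. So $\mathbf u\in\mathcal V$ except with probability $p\cdot4^{-n}$.

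We claim that $\pi(\mathbf v)\le1/2$ for every $\mathbf v\in\mathcal V$ other than $\mathbf u$. Suppose $\pi(\mathbf v)>1/2$. Then every $\kappa\in\mathbb Z_p$ is a difference of two elements satisfying the event that defines $\pi(\mathbf v)$. So there is a function $f$ with $\kappa\mathbf u-f(\kappa)\mathbf v\in B_2$ for all $\kappa$. It follows that
$$\big(f(\kappa+\kappa')-f(\kappa)-f(\kappa')\big)\mathbf v\in B_6.$$
Since $\mathbf v\in\mathcal V$, the function $f$ is additive. Thus all multiples of $\mathbf u-f(1)\mathbf v$ lie in $B_2$, which forces $\mathbf u=f(1)\mathbf v$. The first coordinates give $f(1)=1$, so $\mathbf v=\mathbf u$. This proves the claim.

Since $|\mathcal V|\le p^{n+1}$, Lemma 3.1 with $r=n(n+2)$ and $W=\Theta(n^4)$ recovers $\mathbf u$, and hence $x$, with probability $1-o(1)$. The doubling chains have length $O(\log n)$. Each sample is a sum of $O(n\log n)$ terms. Evaluating all samples in parallel along binary trees takes $O(\log n)$ rounds and $O(n^3\log n)$ queries. ∎

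## References

[BBBV97] C. Bennett, E. Bernstein, G. Brassard, U. Vazirani. Strengths and weaknesses of quantum computing. *SIAM J. Comput.*, 1997.

[BBC+01] R. Beals, H. Buhrman, R. Cleve, M. Mosca, R. de Wolf. Quantum lower bounds by polynomials. *J. ACM*, 2001.

[Ben89] C. Bennett. Time/space trade-offs for reversible computation. *SIAM J. Comput.*, 1989.

[BGMW92] E. Brickell, D. Gordon, K. McCurley, D. Wilson. Fast exponentiation with precomputation. EUROCRYPT 1992.

[BM09] B. Barak, M. Mahmoody-Ghidary. Merkle puzzles are optimal. CRYPTO 2009.

[CEMM98] R. Cleve, A. Ekert, C. Macchiavello, M. Mosca. Quantum algorithms revisited. *Proc. R. Soc. A*, 1998.

[CW00] R. Cleve, J. Watrous. Fast parallel circuits for the quantum Fourier transform. FOCS 2000.

[EG24] M. Ekerå, J. Gärtner. Extending Regev's factoring algorithm to compute discrete logarithms. PQCrypto 2024. arXiv:2311.05545.

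[EH17] M. Ekerå, J. Håstad. Quantum algorithms for computing short discrete logarithms and factoring RSA integers. PQCrypto 2017. arXiv:1702.00249.

[Eke21] M. Ekerå. Quantum algorithms for computing general discrete logarithms and orders with tradeoffs. *J. Math. Cryptol.*, 2021.

[Hha24] M. Hhan. A new approach to generic lower bounds: classical/quantum MDL, quantum factoring, and more. arXiv:2402.11269.

[HYY24] M. Hhan, T. Yamakawa, A. Yun. Quantum complexity for discrete logarithms and related problems. CRYPTO 2024. arXiv:2307.03065.

[Mau05] U. Maurer. Abstract models of computation in cryptography. IMA Cryptography and Coding, 2005.

[Reg25] O. Regev. An efficient quantum factoring algorithm. *J. ACM*, 2025.

[Sch78] A. Schinzel. An inequality for determinants with real entries. *Colloq. Math.*, 1978.

[Sho94] P. Shor. Algorithms for quantum computation: discrete logarithms and factoring. FOCS 1994.

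[Sho97] V. Shoup. Lower bounds for discrete logarithms and related problems. EUROCRYPT 1997.

[Unr07] D. Unruh. Random oracles and auxiliary input. CRYPTO 2007.

[Yao76] A. Yao. On the evaluation of powers. *SIAM J. Comput.*, 1976.

[Zha12] M. Zhandry. Secure identity-based encryption in the quantum random oracle model. CRYPTO 2012.

[Zha15] M. Zhandry. Quantum oracle classification – the case of group structure. arXiv preprint, 2015.

[Zha19] M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. CRYPTO 2019.

[Zha21] M. Zhandry. Redeeming reset indifferentiability and applications to post-quantum security. ASIACRYPT 2021.

[Zha22] M. Zhandry. To label, or not to label (in generic groups). CRYPTO 2022.
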